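\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\cA{{\mathcal A}}
\newcommand\cK{{\mathcal K}}
\newcommand\cO{{\mathcal O}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fs{{\mathfrak s}}
\newcommand\ft{{\mathfrak t}}
\newcommand\fu{{\mathfrak u}}
\newcommand\fsl{{\mathfrak{sl}}}
\newcommand\fgl{{\mathfrak{gl}}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Aut{\operatorname{Aut}}
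\newcommand\Der{\operatorname{Der}}
\newcommand\End{\operatorname{End}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Lie{\operatorname{Lie}}

\title[Vector fields and homogeneity]
{Vector fields and homogeneity of projective varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a nonsingular projective variety of characteristic
$p\ge5$ with globally generated tangent bundle is the product of an
abelian variety and a flag variety. The bound on $p$ is sharp. The
main tool is a fixed point theorem for infinitesimal unipotent groups.
\end{abstract}

\maketitle

\section{Introduction}

A complex projective manifold whose tangent bundle is generated by
global sections is the product of an abelian variety and a flag
variety. The proof has two steps. One integrates the vector fields to
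a transitive group action, and then one decomposes the homogeneous
space by the theorem of Borel and Remmert \cite{BR}.

\smallskip

The second step survives in characteristic $p>0$, provided non-reduced
stabilizers are allowed; see Sancho de Salas \cite{Sa} and Brion
\cite[Thm.~4]{Br}. The first step does not, because the automorphism
group scheme may be non-reduced. Brion illustrates this with Igusa's
varieties, which have a trivial tangent bundle and are not homogeneous
\cite{Ig}, \cite[Ex.~6.5]{Br}. Here we determine the characteristics
in which the conclusion holds nevertheless: they are all but $2$ and $3$.

\smallskip

We work over an algebraically closed field $k$ of characteristic
$p>0$. Unless stated otherwise, varieties are nonsingular, projective
and connected. A \emph{flag variety} is a quotient $G/P$, with $G$
semi-simple and $P$ a \emph{reduced} parabolic subgroup. An
\emph{algebra of vector fields} on $X$ is a restricted subalgebra
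$\fg\subset H^0(X,\cT_X)$; this amounts to a faithful action of a
group scheme of height one. We write $\fg(x)$ and $\fg_x$ for the
image and the kernel of the evaluation $\fg\to T_xX$. We call $\fg$
\emph{transitive} if it generates $\cT_X$, and \emph{unipotent} if all
its elements are $p$-nilpotent.

\smallskip

Borel's fixed point theorem is false for infinitesimal groups. Our
first result is a substitute for it.

\begin{theorem}\label{thm:fixed}
Let $X$ be a separably rationally connected variety of dimension $n$,
and $\fu$ a unipotent algebra of vector fields on $X$. Then there is a
point $x\in X$ such that
$$
(p-1)\dim\fu(x)\le n .
$$
\end{theorem}

The inequality is sharp (Example \ref{ex:sharp}). For
one-dimensional $\fu$, fixed points were obtained by Kanemitsu and
Watanabe \cite{KW}, who twist $X$ by a torsor over a curve and apply
the theorem of de Jong and Starr \cite{dJS}, following an idea of
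Koll\'ar. We use the same twist, with a connection having a generic pole.
Bounds of a similar shape for $p$-groups come from the denominators of
the Todd class; see \cite{Ha}.

\begin{theorem}\label{thm:trivial}
A variety with trivial tangent bundle has a finite \'etale cover which
is an abelian variety. If $p\ge5$, it is itself an abelian variety.
\end{theorem}

For ordinary varieties, the first assertion is due to Mehta and
Srinivas \cite{MS}. The second one was conjectured by K.~Li
\cite[Conj.~4.1]{Li}; see \cite{EY,Jo,RS} for earlier progress. Our
proof adapts an argument of Gl\"ockner and Willis on contraction groups
\cite{GW} to the fundamental group scheme. It then uses crystalline
companions in the manner of Koshikawa \cite{Ko}.

\smallskip

The core of the paper is the opposite case.

\begin{theorem}\label{thm:fano}
Assume $p\ge5$. Let $\fg$ be a transitive algebra of vector fields on
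a Fano variety $X$. Then $X$ is a flag variety $G/P$, where $G$ is
semi-simple of adjoint type and
$$
[\Lie G,\Lie G]\subset\fg\subset\Lie G .
$$
\end{theorem}

The proof relies on Theorem \ref{thm:fixed} and on the classification
of simple Lie algebras by Block, Wilson, Strade and Premet. The
statement fails for $p=2,3$ (Example \ref{ex:small}).

\begin{theorem}\label{thm:product}
Assume $p\ge5$. The tangent bundle of a variety $X$ is globally
generated if and only if $X$ is the product of an abelian variety and a
flag variety. In particular, every such variety is homogeneous.
\end{theorem}

This too fails for $p=2,3$ (Example \ref{ex:igusa}).

\smallskip

Kanemitsu and Watanabe ask whether a Fano variety with nef tangent
bundle is a flag variety \cite[Question~1.8]{KW}. In characteristic
$p$ this is known in small dimensions, see \cite{TW} and its references.
Over the complex numbers it is the Campana--Peternell conjecture, whose
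proof has been announced by Jiang and J.~Li \cite{JL}; we do not use
their work. Theorem \ref{thm:fano} answers the question for globally
generated tangent bundles and $p\ge5$. We do not settle the nef case,
nor the case of Fano varieties in characteristics $2$ and $3$.

\smallskip

Sections 2--5 contain the proofs of the four theorems, and Section 6
the examples.

\section{Proof of Theorem \ref{thm:fixed}}

By \cite{dJS}, a separably rationally connected variety over $k(t)$
has a rational point. We use this in the following form. A vector field
$\theta$ is \emph{toral} if $\theta^p=\theta$.

\begin{lemma}\label{lem:ode}
Let $X$ be separably rationally connected, and let
$A\in H^0(X,\cT_X)\otimes k(t)$ satisfy $(\partial_t+A)^p=0$. Then
there is a morphism $f:\bP^1\to X$ such that $f'(t)=A(t)(f(t))$.
In particular, every toral vector field on $X$ has a zero.
\end{lemma}

\begin{proof}
The derivation $\partial_t+A$ is a descent datum on $X_{k(t)}$
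relative to $k(t)/k(t^p)$. The resulting variety over $k(t^p)$ has a
rational point. This point yields a section whose ideal is stable under
$\partial_t+A$, which is the required equation. If $\theta$ is toral,
we may take $A=\theta/t$. Then $tf'=\theta(f)$, so $\theta$ vanishes at
$f(0)$.
\end{proof}

Suppose now that $\dim\fu(x)\ge c$ for all $x$, where $(p-1)c>n$. We
construct an $A$ for which the above equation has no solution.

For a $k$-algebra $R$, put $R_\epsilon=R[\epsilon]/(\epsilon^p)$. Let
$U$ be the group scheme of height one with Lie algebra $\fu$, and let
$$
\cU(R)=\ker\big(U(R_\epsilon)\to U(R)\big).
$$
This group acts on the set of jets $X(R_\epsilon)$ and preserves their
base points. The logarithmic derivative identifies $\cU(R)$ with
$\fu\otimes R[\epsilon]/(\epsilon^{p-1})$, so that $\cU$ is an affine
space. If $u$ corresponds to $a(\epsilon)=\sum a_j\epsilon^j$ and $x$
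is a constant jet, then $u\cdot x$ is the unique jet $\gamma$ based at
$x$ with $\gamma'=a(\gamma)$ modulo $\epsilon^{p-1}$.

Cover $X$ by finitely many open subsets $V$, each carrying a morphism
$\phi:V\to\mathbb A^c$ such that $d\phi:\fu\to k^c$ is surjective at
every point. Put
$$
\Sigma_V=\{(u,x)\in\cU\times V\mid \phi(u\cdot x)=\phi(x)\}.
$$
The coefficient of $\epsilon^{j+1}$ in $\phi(u\cdot x)$ is
$d\phi_x(a_j)/(j+1)$ plus a function of $x,a_0,\dots,a_{j-1}$. Hence
each fiber of $\Sigma_V\to V$ has codimension $(p-1)c>n$ in $\cU$.
So a nonzero polynomial $\Phi$ on $\cU$ vanishes on the projections of
all the $\Sigma_V$. Solving for the $a_j$ successively, we also obtain:
\begin{quote}
$(*)$ if $R$ is local and $\gamma\in V(R_\epsilon)$, then
$\phi(v\cdot\gamma)$ is constant for some $v\in\cU(R)$.
\end{quote}

Embed $\fu$ into the strictly upper triangular matrices. This gives a
filtration $\fu=\fu^1\supset\fu^2\supset\cdots$ with
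$[\fu^i,\fu^j]\subset\fu^{i+j}$ and $(\fu^i)^{[p]}\subset\fu^{pi}$.
Choose an adapted basis $e_i$, of degrees $w_i\ge1$, and put
$$
\Lambda=\bigoplus_i k[t]\,t^{-pw_i}e_i,\qquad
\Lambda^j=\Lambda\cap(\fu^j\otimes k(t)).
$$
Then $\Lambda$ is a restricted Lie algebra, stable under $\partial_t$.
Give weight $w_i$ to the coefficient of $\epsilon^je_i$ on $\cU$.
Choose a point $(a_{ij})\in\cU(k)$ at which the part of highest weight
of $\Phi$ does not vanish.

We claim that there is $A\in\Lambda$ with $(\partial_t+A)^p=0$ and
\begin{equation}\label{eqn:A}
A\equiv\sum_i\sum_{j\le p-2}a_{ij}\,t^{j-pw_i}e_i
\pmod{t^{p-1}\Lambda}.
\end{equation}
Start from the right-hand side, and suppose that
$\psi=(\partial_t+A)^p$ lies in $\Lambda^j$. Since $\psi$ commutes with
$\partial_t+A$, we have $\partial_t\psi\in\Lambda^{j+1}$. By Jacobson's
formula,
$$
(\partial_t+A+t^{p-1}\psi)^p\equiv
\psi+\partial_t^{p-1}(t^{p-1}\psi)\equiv0\pmod{\Lambda^{j+1}}.
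$$
The claim follows after finitely many steps.

Let $f$ be given by Lemma \ref{lem:ode}, and put $R=k[t]_{(t)}$. Then
$f\in V(R)$ for some $V$. The jet $\gamma=f(t+\epsilon)\in V(R_\epsilon)$
equals $u\cdot f$, where $u\in\cU(k(t))$ corresponds to $A(t+\epsilon)$.
Choose $v\in\cU(R)$ as in $(*)$. Then $\Phi(vu)=0$.

But $vu$ corresponds to $b+\Ad(v)A(t+\epsilon)$, where $b$ has
coefficients in $R$ and $\Ad(v)$ acts trivially on each
$\fu^j/\fu^{j+1}$. By (\ref{eqn:A}), the coordinates of $vu$ lie in
$t^{-pw_i}(a_{ij}+tR)$. Hence $\Phi(vu)\ne0$, a contradiction.

\section{Proof of Theorem \ref{thm:trivial}}

Let $M$ have a trivial tangent bundle and dimension $n>0$. \'Etale covers
lift along specializations, and a projective deformation of an abelian
variety is abelian \cite[Thm.~6.14]{MFK}. To prove the first assertion,
we may therefore assume that $M$ is defined over $\bF_q$ and has a
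rational point.

A vector bundle is \emph{numerically flat} if it and its dual are nef.
We use the following results of Langer \cite{La}. These bundles form a
Tannakian category, stable under extensions. Over $\bF_q$ there are only
finitely many of each rank. A torsion-free, strongly semistable sheaf
with numerically trivial Chern classes is a numerically flat bundle.

\begin{lemma}\label{lem:finite}
Every irreducible continuous representation of $\pi_1(M)$ on a
finite-dimensional $\overline\bQ_p$-vector space has finite image on
the geometric fundamental group.
\end{lemma}

\begin{proof}
We first show that every convergent $F$-isocrystal on
$M_{\overline\bF_q}$ has a constant Newton polygon. We may take it
irreducible, so that the underlying isocrystal is semi-simple. Since
$\mu_{\max}(\Omega^1_M)\le0$, this isocrystal has a lattice $E$ whose
reduction modulo $p$ is torsion-free and strongly semistable, with
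numerically trivial Chern classes \cite[\S\S3--4]{ES}. The reduction is
thus numerically flat.

Write the $j$th iterate of the Frobenius structure as $p^{a_j}$ times a
map $F^{j*}E\to E$ that is nonzero modulo $p$. A nonzero map of
numerically flat bundles vanishes nowhere. Hence the smallest slope
equals $\lim a_j/j$ at every point. Applying this to the exterior
powers of $E$ proves constancy. By the slope filtration \cite{Ke1}, an
irreducible $F$-isocrystal on $M$ whose determinant has finite order is
therefore unit-root.

Now consider the given representation. After twisting by a character of
the Galois group of $\bF_q$, its determinant has finite order. It
defines an irreducible unit-root $F$-isocrystal \cite{Cr}. By the theory
of companions \cite{Ab,AE,Ke2}, its Frobenius eigenvalues are algebraic
numbers of bounded degree, are units outside $p$, and have all complex
absolute values equal to $1$. Moreover, their conjugates under any
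automorphism of $\overline\bQ$ are the eigenvalues of another
irreducible $F$-isocrystal with determinant of finite order. That one is
unit-root too. So the eigenvalues are roots of unity of bounded order.
By Chebotarev's theorem the character takes finitely many values, and
hence the image is finite.
\end{proof}

Let $\pi$ be the Tannakian group of numerically flat bundles on $M$. By
finiteness, it is Nori's profinite fundamental group scheme. Its
universal torsor $P\to M$ satisfies $H^0(P,\cO)=\bF_q$ and
$H^1(P,\cO)=0$. Write $\pi=H\rtimes\Gamma$, with $H$ local and $\Gamma$
the geometric \'etale fundamental group. Let $F$ and $\varphi$ be the
$q$-Frobenius endomorphisms of $M$ and $\pi$.

Pull-back by $F$ is restriction along $\varphi$. The bundle $F^*F_*E$
is filtered by copies of $E$, because $\Omega^1_M$ is trivial. So $F_*$
preserves numerically flat bundles, and is induction along $\varphi$.
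As $F^*F_*E\to E$ is surjective, $\varphi$ is a closed immersion. Also,
$F_*\cO_M$ corresponds to $\cO(\pi/\varphi\pi)$. Thus
$$
P/\varphi^j\pi\cong M,\qquad [H:\varphi^jH]=q^{jn}.
$$
Every subgroup scheme of finite index in $H$ contains some
$\varphi^jH$. Subgroups will be closed subgroup schemes defined over
$\bF_q$; in particular they are stable under $\varphi$.

\begin{lemma}\label{lem:central}
There is a nontrivial central subgroup $N\subset H$, normal in $\pi$,
such that $N\cap\varphi H=\varphi N$.
\end{lemma}

\begin{proof}
Let $N_l$ be the largest subgroup of $H$ such that $\varphi^lN_l$ is
normal in $\pi$. It has finite index, and $N_{l+1}\subset N_l$. If
$N_l\subset\varphi H$, then $N_l\subset\varphi N_{l+1}\subset\varphi N_l$.
This forces $N_l=1$, which is absurd as $H$ is infinite. Since
$H/\varphi H$ is finite, $N=\bigcap N_l$ is not contained in
$\varphi H$. All $\varphi^lN$ are normal in $\pi$.

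Let $S_j$ be the preimage of $N$ under $\varphi^j:H\to H$. These
subgroups increase, so their images in $H/\varphi H$ are constant for
$j\ge j_0$. For such $j$ we get $S_j=S_{j_0}\,\varphi(S_{j+1})$.
Iterating gives $S_j\subset S_{j_0}\varphi^iH$ for all $i$, whence
$S_j=S_{j_0}$. It follows that $N\cap\varphi^{j_0+1}H\subset\varphi N$.
So $N/\varphi N$ is finite.

Fix $j$, and let $\pi$ act by conjugation on
$V_l=\cO(\varphi^lN/\varphi^{l+j}N)$. Then $V_l\cong\varphi^*V_{l+1}$.
There are finitely many representations of this dimension, so
$\varphi^lH$ acts trivially on all of them for large $l$. Hence $H$
acts trivially on $V_0$. As $j$ is arbitrary, $N$ is central in $H$.

Finally, for $l\ge1$ the subgroup $\varphi^lS_1\subset N$ is central in
$H$ and normalized by $\Gamma$. It is therefore normal in $\pi$, and
$S_1=N$.
\end{proof}

\begin{lemma}\label{lem:aut}
Some finite \'etale cover of $M_{\overline\bF_q}$ has an automorphism
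group of positive dimension.
\end{lemma}

\begin{proof}
The group $Q_j=N/\varphi^jN$ acts freely on
$\widetilde M=P/\varphi^jH$, which is the universal \'etale cover of
$M=P/\varphi^j\pi$. Under the inclusions $\varphi:Q_j\to Q_{j+1}$, the
$Q_j$ are the Frobenius kernels of a commutative formal Lie group $\cA$
of positive dimension. The group $\Gamma$ acts on $\cA$, its action on
$Q_j$ being conjugation through $\varphi^j$.

Suppose that $\cA$ is killed by $p^c$. Extend scalars to
$\overline\bF_q$. Let $L$ be ample on $M$, with pull-back $\widetilde L$
to $\widetilde M$. Let $a$ be a point of $Q_j$ with values in a local
Artin ring. The bundle $a^*\widetilde L\otimes\widetilde L^{-1}$ becomes
trivial on $P$, as $H^1(P,\cO)=0$. So it is defined by a character of
$\varphi^jH$. Since $N$ is central, such bundles are invariant under
$Q_j$. Hence $a\mapsto a^*\widetilde L\otimes\widetilde L^{-1}$ is a
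homomorphism, and $\widetilde L^{p^c}$ is $Q_j$-invariant.

The theta group of $\widetilde L^{p^{2c}}$ over $Q_j$ is then
commutative, hence split. Two splittings differ by a character of
$Q_j$. So $\widetilde L^{p^{3c}}$ has a canonical $Q_j$-linearization,
necessarily compatible with $\Gamma$. Thus $L^{p^{3c}}$ descends along
the finite morphism $M\to P/(N\varphi^j\pi)$, of degree $|Q_j|$. Then
$|Q_j|$ divides $p^{3cn}(L^n)$ for every $j$, a contradiction.

Therefore $\cA'=p^c\cA$ is a nonzero $p$-divisible group for large $c$.
The algebra $E=\End(\cA'_{\overline\bF_q})\otimes\bQ_p$ is a continuous
representation of $\pi_1(M)$: the geometric fundamental group acts by
left multiplication, and the Galois group naturally. Apply Lemma
\ref{lem:finite} to an irreducible subrepresentation of
$E\otimes\overline\bQ_p$. We find that an open subgroup
$\Gamma'\subset\Gamma$ fixes a nonzero endomorphism of $\cA'$, and so
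acts trivially on its image. The Frobenius kernels of this image act
freely on $\widetilde M/\Gamma'$, and their orders are unbounded.
\end{proof}

We now argue by induction on $n$. By Lemma \ref{lem:aut}, we may assume
that $B=\Aut^0(M)_{\rm red}$ is nontrivial. Nonzero vector fields on $M$
have no zeros, so the stabilizers in $B$ are \'etale. By Borel's theorem,
$B$ is an abelian variety. By \cite[Thm.~2]{Br}, $M\cong B\times^KY$ for
a finite subgroup scheme $K\subset B$.

Replace $M$ by a component of its \'etale cover $B\times^{K^0}Y$. Then
$B$ acts freely, and $M\to M/B$ is induced from a $K^0$-torsor. The
tangent bundle of $M/B$ is trivial, since its pull-back to $M$ is.
After a further \'etale cover, $C=M/B$ is an abelian variety. Every
finite torsor over $C$ is induced from a multiplication map $C\to C$
\cite{No}. Hence $M\cong(B\times C)/C[r]$ for some $r$, and $M$ is an
abelian variety.

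It remains to prove the second assertion, over any $k$. Write $M=A/\Delta$,
where $A$ is an abelian variety and $\Delta$ is a finite group that acts
freely and contains no nontrivial translation. Then $\Delta$ acts
trivially on $\Lie A$. Suppose that some element of $\Delta$ has prime
order $\ell$. Let $\sigma$ be its linear part, and let $g>0$ be the
dimension of $A'=(1-\sigma)A$. On $A'$ we have
$1+\sigma+\dots+\sigma^{\ell-1}=0$ and $d\sigma=1$. Thus $\ell=p$, and
$1-\sigma$ has degree $p^{2g/(p-1)}$ on $A'$. But $1-\sigma$ factors
through Frobenius, so its degree is at least $p^g$. Hence $p\le3$.

\section{Proof of Theorem \ref{thm:fano}}

From now on, $p\ge5$. For restricted Lie algebras we refer to
\cite{SF}. Recall that tori lift along surjective homomorphisms, and
that their centralizers then surject. An algebra with no nonzero toral
element is unipotent. The zero scheme $X^\ft$ of a torus $\ft$ of vector
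fields is nonsingular, and $\ft$ acts faithfully on $T_xX$ for
$x\in X^\ft$. In particular, an element of $\fg_x$ is $p$-nilpotent if
it acts nilpotently on $T_xX$.

\begin{lemma}\label{lem:fibration}
Let $\fg$ be transitive on a variety $Z$. There is a smooth morphism
$Z\to M$ onto an abelian variety, whose fibers are separably rationally
connected Fano varieties. The kernel of $\fg\to H^0(M,\cT_M)$ is
transitive on every fiber.
\end{lemma}

\begin{proof}
By \cite[Thm.~1.7]{KW}, such a morphism exists with $\cT_M$ numerically
flat. Vector fields descend to $M$. So $\cT_M$ is globally generated,
hence trivial, and Theorem \ref{thm:trivial} applies. The last assertion
holds because a vector field on $M$ with a zero is zero.
\end{proof}

Let $X$ and $\fg$ be as in Theorem \ref{thm:fano}, with $n=\dim X>0$.
Then $X$ is separably rationally connected \cite[Thm.~1.3]{KW}. If
$\fg$ has a unipotent subalgebra of codimension $\delta$, that
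subalgebra has rank at least $n-\delta$ everywhere. So Theorem
\ref{thm:fixed} gives
\begin{equation}\label{eqn:delta}
3n\le4\delta .
\end{equation}

Let $\rho$ be the largest dimension of a torus contained in some
$\fg_x$. By (\ref{eqn:delta}) and Lemma \ref{lem:ode}, $\rho\ge1$.
Every torus is generated by one element, and the dimension of the
torus generated by the semi-simple part of $\xi$ is lower semicontinuous
in $\xi$. So the value $\rho$ is attained on a dense open subset
$X^0\subset X$.

For any torus $\ft\subset\fg$, the centralizer $\fg^\ft$ is transitive
on each component $Z$ of $X^\ft$. Apply Lemma \ref{lem:fibration} to $Z$.
Lifting tori, we see:
\begin{quote}
$(**)$ the algebra induced on a fiber of $Z\to M$ has invariant $\rho$
at most $\rho-\dim\ft$. If $\dim\ft=\rho$, then $Z$ is an abelian
variety.
\end{quote}

We shall treat in turn the cases $\rho=1$, $\rho=2$ and $\rho\ge3$.
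First we recall what is needed from the structure theory; see
\cite{PS}, and \cite[Chaps.~3, 4, 6, 7]{St}.

\smallskip

(a) A non-abelian minimal ideal of a Lie algebra is isomorphic to
$S\otimes O_m$, where $S$ is simple and
$O_m=k[y_1,\dots,y_m]/(y_1^p,\dots,y_m^p)$. Its derivation algebra is
$(\Der S\otimes O_m)\rtimes\Der O_m$. Its proper ideals lie in
$S\otimes\fm$, where $\fm$ is the maximal ideal of $O_m$.

(b) A simple algebra $S$ is either classical, or of Cartan or Melikian
type. In the latter cases it has a standard filtration $S_{(j)}$, with
last nonzero term $S_{(h)}$, and $S_{(-1)}$ generates $S$. The space
$\gr_{-1}$ is a faithful simple module over $\gr_0=[\gr_{-1},\gr_1]$. No
nonzero homogeneous element of degree $\ge0$ centralizes $\gr_{-1}$, and
none of degree $<0$ centralizes $\gr_1$. The algebra $\gr_0$ is one of
$\fgl_r$, $\fsl_r$, $\mathfrak{sp}_{2r}$, $\mathfrak{csp}_{2r}$.

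(c) Call $S$ \emph{small} if $\gr_0$ is $\fgl_1$ or $\fsl_2$. Then $S$
is $W(1;\nu)$, or it is Hamiltonian of type $H(2;(n_1,n_2))$, in which
case we put $\nu=n_1+n_2$. For $W(1;\nu)$ we have
$h=\dim S_{(1)}=p^\nu-2$. In the Hamiltonian case, $\gr S$ contains
$H(2;(n_1,n_2))^{(2)}$, so that $h\ge p^{n_1}+p^{n_2}-5$ and
$\dim S_{(1)}\ge p^\nu-7$. In both cases the derivations preserving the
filtration have codimension at most $\nu$ in $\Der S$. Indeed, the
derivations of negative degree of the graded algebra are spanned by
the $\partial_i^{p^j}$ with $0\le j<n_i$ \cite[Thm.~7.1.2]{St}.

(d) All other non-classical $S$ satisfy $h\ge2p-3$ and
$\dim S_{(1)}\ge2p^2-6$.

\smallskip

The next lemma bounds $n$ from below, and will be played off against
(\ref{eqn:delta}).

\begin{lemma}\label{lem:lower}
Let $\fu\subset\fg$ be a unipotent ideal such that $\fg/\fu$ has a
unique minimal ideal $I$, and assume that $I=S\otimes O_m$ is
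non-abelian.

{\rm (i)} We have $n\ge4m+1$.

{\rm (ii)} If $S$ is not classical, then $n\ge h$ or
$n(n+1)/2\ge\dim S_{(1)}$.

{\rm (iii)} If $S$ is small and $\nu\ge2$, then $n\ge4\nu-1$.
\end{lemma}

\begin{proof}
Note that $\fg/\fu$ embeds in $\Der I$. Let $L=k(X)$, and let
$\widehat I\subset\fg$ be the preimage of $I$. Let $\cK$ be the kernel of
$\widehat I\otimes L\to\Der L$, with images $\cK_I\subset I\otimes L$
and $\cK_S\subset S\otimes L$. These Lie algebras over $L$ have
codimension at most $n$. The algebra $\fg$ acts on $\fg\otimes L$
through both factors, and preserves $\cK$. Moreover, $\cK$ acts
$L$-linearly on the $n$-dimensional space $\Der L$, compatibly with $\fg$.

(i) Assume $m\ge1$, and filter $I$ by the $S\otimes\fm^j$. Suppose first
that $\gr_j\cK_I$ is a proper subspace for all $1\le j\le m(p-1)$. Then
$n\ge4m+1$. Indeed, either $\cK_S$ is proper too, or $\gr_1\cK_I$ is an
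$S$-submodule and has codimension at least $3$.

Otherwise, for some $j\ge1$, the space
$$
\cK_I+S\otimes\fm^j\otimes L=\cK_I+S\otimes\fm^{j+1}\otimes L
$$
is $\fg$-stable. Its intersection with $I$ is a nonzero ideal of
$\fg/\fu$, hence is $I$. Since $S$ is perfect, this yields
$\cK_I=I\otimes L$. Filter $\Der L$ by the powers of
$\cK\cap(\fu\otimes L)$. Then $I\otimes L$ acts on the associated graded
space. The kernel $J$ is a $\fg$-stable ideal of $p$-nilpotent elements,
so it lies in $S\otimes\fm\otimes L$. The smallest subspace
$J_0\subset I$ with $J\subset J_0\otimes L$ is $\fg$-stable as well.
Thus $J=0$. By Engel's theorem,
$3(p^m-1)\le\dim S\otimes\fm\le n(n-1)/2$, whence $n\ge4m+1$.

(ii) If $\gr_j\cK_S$ is proper for all $1\le j\le h$, then $n\ge h$.
Otherwise $\cK_S+S_{(j)}\otimes L=\cK_S+S_{(j+1)}\otimes L$ for some
$j\ge1$. This space is stable under the preimage of $S_{(-1)}$ in
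$\widehat I$, hence under $\widehat I$. As above, it is $S\otimes L$. So
$\gr\cK_S$ contains all of $\gr S$ in degrees $\le1$.

By (b), the graded space of a nonzero ideal of $\cK_S$ then contains
$\gr_{-1}$, and hence $\gr_0$. So no such ideal consists of nilpotent
elements. Therefore an element of $\cK$ that kills all composition
factors of $\Der L$ maps to zero in $\cK_S$. Engel's theorem now gives
\begin{equation}\label{eqn:engel}
\dim\big(\cK_S\cap(S_{(1)}\otimes L)\big)\le n(n-1)/2,
\end{equation}
and (ii) follows.

(iii) This follows from (ii) and (c), unless $S$ is Hamiltonian with
$\nu=2$. In that case $\gr_{-1},\gr_0,\gr_1$ are the binary forms of
degrees $1,2,3$, and we revisit the two alternatives above.

In the first one, the degrees $2,\dots,h$ contribute at least $4$ to the
codimension of $\cK_S$. The degrees $-1,0,1$ contribute at least $3$.
Indeed, if $\gr_0\cK_S$ is everything, then $\gr_1\cK_S=0$. If
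$\gr_{-1}\cK_S$ is everything and $\gr_0\cK_S$ is proper, then
$\gr_1\cK_S$ has codimension at least $2$. In the remaining case each of
the three degrees contributes.

In the second alternative, $\gr\cK_S$ contains $H(2;(1,1))^{(2)}$, which
is generated by the forms of degree $\le3$. So the left-hand side of
(\ref{eqn:engel}) is at least $p^2-7\ge18$. Either way, $n\ge7$.
\end{proof}

\begin{proposition}\label{prop:one}
If $\rho=1$, then $X=\bP^1$ and $\fg=\fsl_2$.
\end{proposition}

\begin{proof}
It suffices to show that $n=1$, since every proper subalgebra of
$\fsl_2$ fixes a point of $\bP^1$.

\smallskip\noindent\emph{Step 1: two constraints on $\fg$.}
Let $\theta\ne0$ be toral. It has a zero by Lemma \ref{lem:ode}. By
$(**)$, each component $Z$ of $X^\theta$ is an abelian variety. The
kernel of $\fg^\theta\to H^0(Z,\cT_Z)$ is unipotent modulo $k\theta$.
Hence \emph{$\fg^\theta$ is solvable}.

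Next, \emph{for every restricted ideal $\fa$, either $\fa$ or $\fg/\fa$
is unipotent}. To see this, choose $e$ such that $\xi_*=\xi^{[p]^e}$ is
semi-simple for all $\xi\in\fg$. On the irreducible variety
$\{(x,\xi)\mid\xi\in\fg_x,\ \xi_*\ne0\}$ we have
$\xi_*^{[p]}=\psi\,\xi_*$, with $\psi$ an invertible function. In a
faithful restricted $\fg/\fa$-module, $\psi^{-1}\xi_*^{p-1}$ is an
idempotent, so its rank is constant. Every nonzero toral element occurs
as some $\xi$. So all of them lie in $\fa$, or none does.

Let $\fu$ be the largest unipotent ideal, and put $\bar\fg=\fg/\fu$.

\smallskip\noindent\emph{Step 2: $\bar\fg$ has a nonzero abelian ideal.}
The $p$-closure of this ideal contains a nonzero toral element, which is
central. Lift it to a toral $\theta\in\fg$. By Step 1,
$\bar\fg/k\theta$ is unipotent, so $\bar\fg$ is nilpotent. Let $Z$ be a
component of $X^\theta$, of dimension $d$ and codimension $e\ge1$. Put
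$\fh=\fg^\theta$. The kernel $\fk$ of $\fh\to H^0(Z,\cT_Z)$ has
codimension $d$.

Let $W$ be a subquotient of the generic fiber of the normal bundle of
$Z$, irreducible under $k(Z)$ and $\fh$ together. The ideal $\fk$ acts
$k(Z)$-linearly on $W$, and $\theta$ acts invertibly. Let $R$ be the image
of the restricted enveloping algebra $u(\fk)$ in $\End_{k(Z)}W$. By
irreducibility, $R$ has no nonzero $\fh$-stable nilpotent ideal. Every
simple $R$-module occurs in $W$, so the kernel of
$R\otimes k(Z)\to\End_{k(Z)}W$ lies in
$\operatorname{rad}(R)\otimes k(Z)$. Its coefficients span an
$\fh$-stable nilpotent ideal of $R$, so this kernel is zero. Thus
$\dim R\le e^2$.

The quotient algebra $u(\fh)\otimes_{u(\fk)}R$ of $u(\fh)$ has dimension
at most $p^de^2$. So $\fh$ has a simple restricted module $V$ of
dimension at most $p^{d/2}e$, on which $\theta\ne0$. It is killed by
$\fh\cap\fu$, hence is a module over the nilpotent algebra $\bar\fg$.
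Therefore $V$ is induced from a character of a restricted subalgebra
containing $\theta$ \cite[Chap.~5]{SF}. The codimension $s$ of this
subalgebra satisfies $s\le d/2+\log_5e$. The kernel of the character is
unipotent, so (\ref{eqn:delta}) gives $3(d+e)\le4(s+1)$. Hence
$d+3e\le4+4\log_5e$. This forces $e=1$ and $d\le1$; then $s=0$ and $n=1$.

\smallskip\noindent\emph{Step 3: $\bar\fg$ has no nonzero abelian ideal.}
Let $I=S\otimes O_m$ be a minimal ideal, with $p$-closure $I_p$. By Step
1, $\bar\fg/I_p$ is unipotent. So $I$ is the only minimal ideal, and all
toral elements lie in $I_p$.

A classical algebra other than $\fsl_2$ has a nonzero toral element with
non-solvable centralizer. So does $\gr_0S$, if $S$ is non-classical and
not small. Such elements lift to $\fg$. By Step 1, $S$ is therefore
$\fsl_2$ or small.

Consider the elements of $\bar\fg$ that preserve $S\otimes\fm$ and, if
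$S$ is small, the filtration of $S$. They form a subalgebra of
codimension at most $m+\nu$, where $\nu=0$ for $\fsl_2$. It acts on
$\gr_{-1}S$ through $\fgl_1$ or $\fsl_2$, since $\fgl_2$ is excluded by
Step 1. For $S=\fsl_2$ we use its action on $S$ instead. Take the
preimage of a maximal unipotent subalgebra. A toral element of this
preimage is $O_m$-linear and acts trivially on $S$, so it is zero. We
obtain a unipotent subalgebra of $\fg$ of codimension
$$
\delta\le m+\nu+2,\qquad\text{and}\qquad
\delta\le m+2\ \text{ if }\nu\le1 .
$$

If $\nu\ge2$, then (\ref{eqn:delta}) and Lemma \ref{lem:lower} give
$3n\le(n-1)+(n+1)+8$. So $n\le8$, $m\le1$ and $\nu=2$. But then
$\delta\le5$ and $n\le6$, contrary to Lemma \ref{lem:lower} (iii). Hence
$\nu\le1$ and $3n\le(n-1)+8$. This gives $m=0$ and then $n\le2$.
Moreover, $\bar\fg$ is $\fsl_2$ or $W(1;1)$.

Suppose that $n=2$. As $X$ has no negative curve, it is $\bP^2$ or
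$\bP^1\times\bP^1$. In the first case, $\fg\subset\fsl_3$ acts
irreducibly on $k^3$, so $\fu=0$. The algebra $W(1;1)$ has no faithful
module of dimension $<p-1$. So $\fg=\fsl_2$, and it preserves a conic.
In the second case, both projections $\fg\to\fsl_2$ are onto, with
kernel $\fu$. So $\fg$ is the graph of an automorphism of $\fsl_2$, and
it preserves the graph of an automorphism of $\bP^1$. Both conclusions
contradict transitivity.
\end{proof}

\begin{lemma}\label{lem:curves}
Assume $\rho\ge2$, and let $\ft\subset\fg_x$ be a torus of dimension
$\rho$.

{\rm (i)} The set $X^\ft$ is finite, and $\fg^\ft\subset\fg_x$.

{\rm (ii)} The $n$ weights of $\ft$ in $T_xX$ are pairwise
non-proportional. For each weight $\chi$, the component $C_\chi$ of
$X^{\ker\chi}$ through $x$ is a projective line, and $\fg^{\ker\chi}$
maps onto $H^0(C_\chi,\cT_{C_\chi})=\fsl_2$.

{\rm (iii)} Every $\ft$-stable solvable ideal of an ideal of $\fg$
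vanishes at $x$. In particular, $\fg$ has no nonzero abelian ideal.
\end{lemma}

\begin{proof}
Let $Z$ be a component of $X^\ft$, and $\chi$ a weight of its normal
bundle. Let $Y$ be the component of $X^{\ker\chi}$ that contains $Z$, and
$Y\to M$ its fibration. As $\ft$ has a zero, it acts trivially on $M$.
By $(**)$ and Proposition \ref{prop:one}, the fibers are projective
lines, and $\ft$ has two zeros on each. So $Y^\ft\to M$ is an \'etale
double cover, and the normal bundle of $Z$ in $Y$ has rank one.

Over a curve mapping to $Z$ we get a ruled surface with two disjoint
sections. Their self-intersections are opposite. They are also
non-negative, because $\cT_Y$ is globally generated. So they are zero.
Thus the normal bundle of $Z$ in $X$ is a sum of numerically trivial
line bundles. Since $\cT_Z$ is trivial by $(**)$, and $X$ is Fano, $Z$
is a point. Then $M$ is a point too. This proves (i) and (ii).

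If a subalgebra as in (iii) does not vanish at $x$, it has nonzero image
in one of the algebras $\fsl_2$ of (ii). This is absurd. Finally, an
abelian ideal of $\fg$ vanishes on $X^0$, hence is zero.
\end{proof}

\begin{lemma}\label{lem:recognition}
Assume $\rho\ge2$. If $\fg$ has an ideal with zero centralizer which is
a direct sum of classical simple algebras, then Theorem \ref{thm:fano}
holds.
\end{lemma}

\begin{proof}
The ideal is $[\Lie G,\Lie G]$ for an adjoint semi-simple group $G$, and
its derivation algebra is $\Lie G$ \cite{Se}. So
$[\Lie G,\Lie G]\subset\fg\subset\Lie G$, and $G$ acts on $\fg$.

Let $x\in X^0$, and let $\ft\subset\fg_x$ be a torus of dimension
$\rho$. It lies in $\Lie T$ for a maximal torus $T\subset G$, and it is
a maximal torus of $\fg$ by Lemma \ref{lem:curves} (i). Hence
$\ft=\fg\cap\Lie T$. As $p\ge5$, the roots remain nonzero and distinct
on $\ft$. So $\fg_x$ is spanned by $\ft$ and a closed set of root spaces.
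By Lemma \ref{lem:curves} (ii), this set contains one of $\pm\alpha$ for
every root $\alpha$. Thus $\fg_x=\fg\cap\Lie P$ for a parabolic subgroup $P$.

The orbit of $\fg_x$ in the Grassmannian $\Gr(\fg)$ is closed, and is
isomorphic to $G/P$. There are finitely many such orbits. So the Tits
morphism $X\to\Gr(\fg)$, $x\mapsto\fg_x$, maps $X$ into one of them. It
is $\fg$-equivariant, hence its differential is the identity of
$\fg/\fg_x$. Being finite and \'etale over the simply connected variety
$G/P$, it is an isomorphism.
\end{proof}

\begin{proposition}\label{prop:two}
Theorem \ref{thm:fano} holds if $\rho=2$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:curves}, $n\le p+1$, and there are finitely many
minimal ideals $I=S\otimes O_m$. Choose $x\in X^0$ at which none of the
nonzero spaces $S\otimes\fm^j$ vanishes, and a torus $\ft\subset\fg_x$ of
dimension $2$. For each $I$ there is a weight $\chi$ such that
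$I^{\ker\chi}$ maps onto $\fsl_2$. Taking the semi-simple part of a
suitable element of $I^\ft$, we find $\theta\in\ft\cap I_p$ with
$\chi(\theta)\ne0$.

Suppose there is a second minimal ideal. The corresponding element
$\theta'$ centralizes $I$, so it spans $\ker\chi$. Thus $I$ maps onto
$\fsl_2$, with kernel $S\otimes\fm$ vanishing at $x$. Hence $I=\fsl_2$.
This holds for all minimal ideals, and Lemma \ref{lem:recognition}
applies. So we may assume that $I$ is unique.

\smallskip

\emph{We show that $m=0$.} The element $\theta$ acts trivially on $O_m$.
Let $\fa$ be the largest proper $\ft$-stable ideal of $O_m$. The local
algebra $O_m/\fa$ is graded by $\bF_p$, and its nonzero homogeneous
elements are invertible. So it has dimension $1$ or $p$, and
$\fm^p\subset\fa$. By Lemma \ref{lem:curves} (iii), $S\otimes\fa$
vanishes at $x$. Hence $m\le1$.

Suppose $m=1$. Then $\fa=0$, and $O_1=k[y]/(y^p-1)$, where $y$ has a
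weight $\beta\ne0$ with $\beta(\theta)=0$. Therefore
$I=I^{\ker\chi}\otimes O_1$ and $I^{\ker\chi}\cong S$, so $S=\fsl_2$. Let
$e_+,e_0,e_-$ be a basis of $I^{\ker\chi}$ of weights $\chi,0,-\chi$.
Then $e_0$ and $e_-$ vanish at $x$, and $e_+$ does not. The abelian ideal
$e_0\otimes O_1$ of $\fg^\theta$ vanishes at $x$, by Lemma
\ref{lem:curves} (ii). So $I\cap\fg_x$ is stable under $e_0\otimes O_1$
and under $\ft$. This gives
\begin{equation}\label{eqn:jets}
I\cap\fg_x=(ke_0+ke_-)\otimes O_1,
\end{equation}
and in particular $n\ge p$. On the other hand,
$\fg\subset(\fsl_2\otimes O_1)\rtimes\Der O_1$ has a unipotent subalgebra
of codimension at most $4$. By (\ref{eqn:delta}), $n=p=5$.

Let $X'$ be the open subset on which $I$ generates $\cT_X$ and $\cT_X$
is an invertible module over $\cO_X\otimes O_1$. It contains $x$. It
contains all of $C_\chi$, since the proof of (\ref{eqn:jets}) applies at
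each point of that curve. On $X'$, the bundle $\cT_X$ has a filtration
with $p$ quotients, all isomorphic to $\cT_X/\fm\cT_X$. This line bundle
is a quotient of $\fsl_2\otimes\cO$ by a family of Borel subalgebras.
So it is the pull-back of $\cO_{\bP^1}(2)$, and it has degree $2$ on
$C_\chi$. Hence $C_\chi$ is very free, and $K_{X'}$ is divisible by $2p$.

The complement of $X'$ contains no prime divisor $D$. Indeed, such a $D$
has degree zero on $C_\chi$, and non-negative degree on all rational
curves, as these are free. A limit of deformations of $C_\chi$ through
$x$ meets $D$. It must then lie in $D$, although $x\notin D$. Thus $K_X$
is divisible by $10$. But $X$ contains a rational curve of anticanonical
degree at most $n+1=6$ \cite{Mo}. This contradiction shows that $m=0$.

\smallskip

It remains to see that $S$ is classical. Otherwise, by Lemma
\ref{lem:lower} (ii), facts (c) and (d), and the bound $n\le p+1$, the
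algebra $S$ is small, and is either $W(1;1)$ or Hamiltonian with $\nu=2$.
In the first case $\fg=\Der S=S$ contains no torus of dimension $2$. In
the second, the elements of $\fg$ that preserve the filtration and are
strictly triangular on $\gr_{-1}S$ form a unipotent subalgebra of
codimension at most $5$. Then $n\le6$, contrary to Lemma \ref{lem:lower}
(iii). We conclude by Lemma \ref{lem:recognition}.
\end{proof}

\begin{proposition}
Theorem \ref{thm:fano} holds if $\rho\ge3$.
\end{proposition}

\begin{proof}
Choose $x\in X^0$ at which no minimal ideal vanishes, and a torus
$\ft\subset\fg_x$ of dimension $\rho$. Write $\fg=\bigoplus\fg_\alpha$ for
the weight decomposition.

Let $\ft'\subset\ft$ be a subtorus of codimension $2$, and $Y$ a
component of $X^{\ft'}$ that meets $X^\ft$. The torus $\ft$ has an
isolated zero on $Y$, and acts trivially on the base of the fibration of
$Y$. So $Y$ is Fano. By $(**)$ and Propositions \ref{prop:one} and
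\ref{prop:two}, $Y$ is a flag variety under a group $G_Y$ of rank at most
$2$, and $\fg^{\ft'}$ maps onto $\Lie G_Y$. Let
$$
r_{\ft'}:\fg^{\ft'}\longrightarrow\prod_Y\Lie G_Y
$$
be the product of these maps. Its image is a product of some of the simple
factors, and $r_{\ft'}(\ft)$ is a maximal torus of the image. So the image
is the Lie algebra of a semi-simple group of rank at most $2$. A root
vector of $\Lie G_Y$ does not vanish at all the points fixed by a maximal
torus. Hence $r_{\ft'}$ kills every vector of nonzero weight that vanishes
on $X^\ft$.

Let $J$ consist of the elements of $\fg$ that vanish to order at least
$2$ on $X^\ft$. Given $\alpha$, and a tangent weight $\chi$ at a point of
$X^\ft$, we can choose $\ft'\subset\ker\alpha\cap\ker\chi$. Therefore:
\begin{itemize}
\item if $\alpha\ne0$, then $J_\alpha$ consists of all elements of
$\fg_\alpha$ that vanish on $X^\ft$;
\item $J_\alpha$ is the common kernel in $\fg_\alpha$ of the $r_{\ft'}$
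with $\ft'\subset\ker\alpha$.
\end{itemize}
The first property gives $[\fg_\beta,J_\alpha]\subset J$ when
$\alpha+\beta\ne0$, and the second gives it when $\alpha+\beta=0$. So $J$
is an ideal that vanishes at $x$, and $J=0$. A $p$-nilpotent element of
$\fg_0$ lies in $J$, because the tangent weights have multiplicity one.
Thus $\fg_0=\ft$, and $\ker r_{\ft'}\subset\ft$.

It follows that each root space is a line, and that
$[\fg_\alpha,\fg_{-\alpha}]=kh_\alpha$ with $\alpha(h_\alpha)=2$. Moreover,
the roots in the span of any two roots form the reduction modulo $p$ of a
root system of rank at most $2$. Cartan matrices of rank $2$ are
invertible modulo $p$. So the roots remain distinct on
$\fh=\sum kh_\alpha$, and non-proportional roots remain
non-proportional.

We claim that if roots $\alpha\ne\pm\beta$ and $\gamma$ satisfy
$\gamma=\beta+j\alpha$ on $\fh$, then this holds on $\ft$. Otherwise they
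span a space $V$ of dimension $3$ over $\bF_p$. Their reflections
generate a group $W$ that fixes $\eta=\gamma-\beta-j\alpha$. The action
of $W$ on the plane $V/\bF_p\eta$ is faithful, since roots are distinct
there. It is irreducible, since the three roots, and also the three
coroots, are pairwise non-proportional. By Dickson's theorem, $W$ has
order prime to $p$ or contains $-1$. In both cases $\bF_p\eta$ has a
$W$-stable complement. That complement contains all three roots, which is
absurd.

Hence $\fs=\fh\oplus\bigoplus_{\alpha\ne0}\fg_\alpha$ is a perfect ideal
with zero centralizer, with abelian Cartan subalgebra $\fh$ acting
diagonally. The spaces $[\fs_\alpha,\fs_{-\alpha}]$ are lines. By the
claim and the rank two case, no string $\beta+\bF_p\alpha$ consists
entirely of weights of $\fs$. By the theorem of Mills and Seligman
\cite[Chap.~II]{Se}, $\fs$ is a direct sum of classical simple algebras.
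Lemma \ref{lem:recognition} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:product}}

The product of an abelian variety and a flag variety has a globally
generated tangent bundle. Conversely, let $\cT_X$ be globally generated,
and let $f:X\to M$ be as in Lemma \ref{lem:fibration}. The algebra
$\fa=H^0(X,\cT_{X/M})$ is transitive on each fiber $X_z$. By Theorem
\ref{thm:fano}, its image $\fa_z$ in $H^0(X_z,\cT_{X_z})$ has no nonzero
abelian ideal. Moreover, the Tits morphism
$$
\tau:X\longrightarrow\Gr(\fa),\qquad x\longmapsto\fa_x
$$
embeds $X_z$ as a conjugacy class of parabolic subalgebras of $\fa_z$,
pulled back to $\fa$.

The kernel of $\fa\to\fa_z$ is the intersection of the annihilators of
some composition factors of the adjoint module $\fa$. So there are
finitely many possible kernels, and finitely many possible images
$\tau(X_z)$. These images have the same dimension, and their union is
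irreducible. Hence they all equal one flag variety $Y$. The morphism
$(f,\tau):X\to M\times Y$ is an isomorphism on all fibers over $M$, and
so is an isomorphism.

\section{Examples}

\begin{example}\label{ex:sharp}
Let $V=k[y]/(y^p)$. The operators $y$ and $\partial_y$ span an abelian
unipotent algebra of vector fields on $\bP(V)=\bP^{p-1}$. It has no
common zero, since $V$ is a simple module. Products of such projective
spaces give equality in Theorem \ref{thm:fixed} for every $n$ divisible
by $p-1$.
\end{example}

\begin{example}\label{ex:small}
Theorem \ref{thm:fano} fails in small characteristics. For $p=2$, the
commuting vector fields $\partial_y$ and $y^2\partial_y$ define a
transitive action of $H=\alpha_2\times\alpha_2$ on $\bP^1$. For $p=3$,
the operators $1,y,\partial_y,y^2,y\partial_y,\partial_y^2$ applied to any
nonzero vector of $k[y]/(y^3)$ span that space. So they define a
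transitive algebra on $\bP^2$, in which $y$ and $\partial_y$ span an
abelian ideal.
\end{example}

\begin{example}\label{ex:igusa}
For $p=2,3$ there is an elliptic curve $E$ with an automorphism $\sigma$
of order $p$ that fixes the origin. It acts trivially on $\Lie E$. Let
$E'$ be an elliptic curve with a point $a$ of order $p$. Following Igusa,
divide $E'\times E$ by $(x,y)\mapsto(x+a,\sigma y)$. The quotient has a
trivial tangent bundle. Its first Betti number is $2$, so it is not an
abelian surface. Thus the bound on $p$ is sharp in Theorems
\ref{thm:trivial} and \ref{thm:product}.

For $p=2$, the flag factor need not split off either. Embed the group
$H$ of Example \ref{ex:small} in a product $A$ of two supersingular
elliptic curves, and put $X=A\times^H\bP^1$. The vector fields coming
from $A$ and from the action of $H$ on $\bP^1$ generate $\cT_X$. A
trivialization of $X\to A/H$ would give an $H$-equivariant morphism
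$A\to\operatorname{PGL}_2$. There is none, since every such morphism is
constant.
\end{example}

\end{document}
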